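\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\mm{\mathfrak{m}}
\DeclareMathOperator*{\hocolim}{hocolim}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{fact}{Fact}
\newtheorem*{question}{Question}

\title{Complex manifolds with prescribed rational cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every closed oriented manifold $M$, and every large $N$ of the right parity, some closed complex manifold has the fundamental group and the rational cohomology ring of $M\times S^1\times S^N$. The extra factor has total Betti number four, which is the least possible. Along the way, we realize every finite complex, rationally, by the attractor of a holomorphic automorphism.
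\end{abstract}

\maketitle

\section{Introduction}

An almost complex structure on a closed manifold restricts the rational cohomology ring, through the integrality of Chern numbers and their relation to the signature and the Euler characteristic. For simply connected manifolds these restrictions were determined by Milivojevi\'c \cite{Mil}. No further restriction coming from \textit{integrability} is known in real dimension six or more, and Yau's Problem 52 \cite{Yau} predicts that there is none.

Sullivan suggested looking for one in the total Betti number, that is, the sum of all Betti numbers. His conjecture on its minimal value led to the following result of Albanese--Milivojevi\'c \cite{AM} and Hu \cite{Hu}, whose last step was found independently by Su \cite{Su}.

\begin{fact}
A closed almost complex manifold of real dimension at least $8$ has total Betti number at least $4$.
\end{fact}

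The Hopf manifolds $S^1\times S^{2n-1}$ attain this bound. In real dimension six the minimum for complex manifolds is $2$, by Alp\"oge's recent complex structure on $S^6$ (see \cite{Engel}). So the minimum does not separate complex from almost complex manifolds, and one is returned to the problem it was meant to probe.

\begin{question}
Which rational cohomology rings, and which Sullivan minimal models, belong to closed complex manifolds?
\end{question}

The difficulty is a shortage of constructions. Taubes \cite{Taubes} realized all finitely presented groups as fundamental groups, and Bosio and Meersseman \cite{BM} realized arbitrary torsion in homology. In both cases the prescribed data arrive together with much other cohomology. Existence is now known in general for open manifolds \cite{QT}, but for closed manifolds it has been established family by family (see e.g.\ \cite{GTY}).

In this paper we prescribe the \textit{entire} ring, at the price of a factor of total Betti number four. Call a finite connected complex of dimension $d$ a \textit{rational Poincar\'e complex} if its rational cohomology ring satisfies Poincar\'e duality in formal dimension $d$. Closed connected oriented smooth manifolds are examples.

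\begin{theorem}\label{hopf}
Let $M$ be a rational Poincar\'e complex of dimension $d$. Let $N\ge 11d+15$ with $N+d$ odd. Then there are a closed connected \textit{complex} manifold $X$ and a continuous map
\[
X\longrightarrow M\times S^1\times S^N
\]
that induces isomorphisms on fundamental groups and on rational cohomology.
\end{theorem}

In particular $X$ and $M\times S^1\times S^N$ have the same Sullivan minimal model, and hence the same Massey products. For even $d$ the extra factor is a Hopf manifold. No family of factors of smaller total Betti number can serve in all large dimensions, as the Fact shows when $M$ is a point.

Nothing is assumed about the signature, the Euler characteristic or any characteristic class. By the realization theorem of Quillen and Sullivan, every finite dimensional graded commutative $\QQ$--algebra $A$ with $A^0=\QQ$, $A^1=0$ and $A^{>d}=0$ is the cohomology ring of a finite complex of dimension $\le d$ (see \cite[\S9, \S17]{FHT}). So Theorem \ref{hopf} applies to every simply connected Poincar\'e duality algebra. For instance, the ring $\QQ[x]/(x^3)$ with $x$ of even degree $\ge4$ belongs to no closed almost complex manifold, yet its tensor product with the cohomology of a large Hopf manifold belongs to a complex one.

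We deduce Theorem \ref{hopf} from a statement about arbitrary finite complexes.

\begin{theorem}\label{main}
Let $K$ be a finite connected complex of dimension $\le d$, and let $n\ge 6d+8$. Then there are a closed connected complex manifold $X$ of complex dimension $n$ and a continuous map $X\to K\times S^1$ that induces isomorphisms on $\pi_1$ and on $H^i(-;\QQ)$ for all $i\le n$.
\end{theorem}

The range reaches the middle dimension, so it determines the whole ring. Indeed, let $H$ be a Poincar\'e duality algebra of formal dimension $2n$ in which $R=H^{\le n}$ is a subalgebra and $H^n=0$. Then $H^{>n}$ is an ideal of square zero, and duality identifies it with the $R$--module $R^\vee$ dual to $R$. Thus
\begin{equation}\label{double}
H\cong R\oplus R^\vee,\qquad (R^i)^\vee\text{ placed in degree }2n-i,\qquad R^\vee\cdot R^\vee=0 .
\end{equation}
For the manifold of Theorem \ref{main} this holds with $R=H^*(K\times S^1;\QQ)$.

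Here are two consequences. The first says that a circle alone suffices for rings which vanish in a wide middle range. The second concerns the manifolds attaining Sullivan's minimum. Total Betti number three forces the complex cobordism class of $\CC\PP^2$ \cite{Hu}, whereas total Betti number four leaves great freedom.

\begin{theorem}\label{gap}
Let $n\ge 6d+8$. Let $B$ be a rational Poincar\'e duality algebra of formal dimension $2n-1$ with $B^1=0$ and $B^i=0$ for $d<i<n$. Then $B\otimes H^*(S^1;\QQ)$ is the cohomology ring of a closed complex manifold.
\end{theorem}

\begin{theorem}\label{groups}
Let $\pi$ be a finitely presented group and let $n\ge 26$. There is a closed complex $n$--fold with total Betti number four and fundamental group $\pi\times\ZZ$ if and only if $H_1(\pi;\QQ)=H_2(\pi;\QQ)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{gap}]
Since $2d<n$, the subspace $A=B^{\le d}$ is a subalgebra. Realize it by a finite complex $K$ of dimension $\le d$, and let $X$ be given by Theorem \ref{main}. By duality $B$ vanishes in degrees strictly between $d$ and $2n-1-d$. So both $H^*(X;\QQ)$ and $B\otimes H^*(S^1;\QQ)$ have the form \eqref{double} with $R=A\otimes H^*(S^1;\QQ)$.
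\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Suppose such a manifold exists. Then $b_1\ge1$, so $b_0$, $b_1$, $b_{2n-1}$ and $b_{2n}$ use up the total. Hence $b_1=1$ and $b_2=0$. The first equality gives $H_1(\pi;\QQ)=0$. The second gives $H_2(\pi;\QQ)=0$, because the second homology of a space surjects onto that of its fundamental group.

Conversely, suppose the two groups vanish, and let $K_2$ be a finite presentation complex of $\pi$. By Hopf's exact sequence, $H_2(K_2;\QQ)$ has a basis of spherical classes. Attaching $3$--cells along them yields a rationally acyclic $3$--complex with fundamental group $\pi$. Now apply Theorem \ref{main} with $d=3$.
\end{proof}

These results do not settle Yau's problem. We do not claim that the map in Theorem \ref{hopf} is a homotopy equivalence, nor that the product itself is complex. The circle is essential to our method, so all our manifolds have Euler characteristic zero.

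The proof generalizes Hopf's construction. A Hopf manifold is the orbit space of a contraction with its fixed point removed. We replace the fixed point by a compact attractor shaped like $K$. The orbit space then bounds the mapping torus, whose rational cohomology only sees the eigenvalue $1$. So we need a holomorphic substitute for the unit interval: an automorphism with two sinks, playing the role of the endpoints, and with no eigenvalue $1$ in positive degrees. We find one among the rational surface automorphisms of Bedford and Kim \cite{BK}. Products of its powers behave like cubes, and $K$ can be assembled from cubes.

Several of these ideas have precedents. Compact complex manifolds were built from basins of H\'enon type maps by Dloussky--Oeljeklaus and by Renaud (see \cite{Renaud}), and attracting basins of rational surface automorphisms appear in \cite{McM}. Monodromy without eigenvalue $1$ is what makes the Betti numbers of Inoue surfaces small \cite{Inoue}. Assembling spaces along the faces of a cube is the polyhedral product construction of toric topology \cite{BP}.

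Section \ref{sec2} treats the orbit space and the surface automorphism. Section \ref{sec3} contains the proofs of Theorems \ref{main} and \ref{hopf}.

\section{Dissipative automorphisms}\label{sec2}

From now on cohomology has rational coefficients. Complex manifolds are Hausdorff and second countable, and their automorphisms are biholomorphic. The mapping torus of an automorphism $\varphi$ of $W$ is
\[
T(\varphi)=(W\times\RR)/\big((w,t+1)\sim(\varphi(w),t)\big).
\]
A \textit{sink} is a fixed point at which all eigenvalues of the differential have modulus less than one. Its \textit{basin} is the set of points whose forward orbits converge to it. The basin is open and invariant, and it is contractible because it is an increasing union of open cells.

We call $\varphi$ \textit{dissipative} if there is a compact set $Q\subset W$ such that every compact $C\subset W$ satisfies $\varphi^j(C)\subset Q$ for all large $j$. An automorphism is dissipative on the basin of any sink. Positive powers and products of dissipative automorphisms are dissipative. If $W$ is a finite union of invariant open sets on each of which $\varphi$ is dissipative, then $\varphi$ is dissipative, since a compact subset of $W$ is a finite union of compact subsets of these open sets.

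\begin{lemma}\label{orbit}
Let $\varphi$ be a dissipative automorphism of a noncompact complex $n$--fold $W$, and put $\Lambda=\bigcap_{j\in\ZZ}\varphi^j(Q)$. Then
\[
X=(W\setminus\Lambda)/\langle\varphi\rangle
\]
is a closed complex $n$--fold. It is the boundary of a compact oriented $(2n+1)$--manifold $Y\subset T(\varphi)$. The inclusions $Y\subset T(\varphi)$ and $X\subset T(\varphi)\setminus T(\varphi|_\Lambda)$ are homotopy equivalences.
\end{lemma}

\begin{proof}
The set $\Lambda$ is compact and invariant. We first show that
\begin{equation}\label{attract}
\varphi^j(C)\subset O\ \text{ for all large }j,
\end{equation}
whenever $C$ is compact and $O$ is an open neighborhood of $\Lambda$. Otherwise there are $w_k\in C$ and $j_k\to\infty$ such that $\varphi^{j_k}(w_k)$ converges to a point $z\in Q\setminus O$. For each $i\in\ZZ$ we have $\varphi^{i+j_k}(w_k)\in Q$ for large $k$, so $\varphi^i(z)\in Q$. Thus $z\in\Lambda$, a contradiction.

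Taking $O=W\setminus C$ in \eqref{attract} shows that $\ZZ$ acts properly discontinuously on $W\setminus\Lambda$. The action is then free, so $X$ is a complex manifold. Let $Q_1$ be a compact neighborhood of $Q$. Every orbit in $W\setminus\Lambda$ meets $Q_1$, and by \eqref{attract} with $C=Q_1$ it has a first point in $Q_1$. That point lies in $Q_1\setminus\varphi(\operatorname{int}Q_1)$, which is a compact subset of $W\setminus\Lambda$. Hence $X$ is compact.

Write $T=T(\varphi)$ and $T_\Lambda=T(\varphi|_\Lambda)$. The manifold $T$ is oriented and carries the flow $\tau_s[w,t]=[w,t+s]$. By \eqref{attract}, this flow moves any compact set into any neighborhood of $T_\Lambda$ as $s\to+\infty$. It also makes $T\setminus T_\Lambda$ a principal $\RR$--bundle over $X$. A smooth section identifies $T\setminus T_\Lambda$ with $X\times\RR$, so that $\tau_s$ is translation. Put
\[
Y=T_\Lambda\cup \big(X\times[0,\infty)\big).
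\]
This set is compact, because $X\times\{s\}$ approaches $T_\Lambda$ as $s\to+\infty$.

The set $X\times(-\infty,0]$ is closed in $T$. Indeed, suppose that $z_k=(x_k,-s_k)$ with $s_k\ge 0$ converges to a point of $T_\Lambda$. Then $s_k\to\infty$ and the $z_k$ lie in a compact set. So $(x_k,0)=\tau_{s_k}(z_k)$ approaches $T_\Lambda$, which is impossible as $X$ is compact. Therefore $Y$ is a manifold with boundary $X\times\{0\}$, and $T$ is obtained from it by attaching the collar $X\times(-\infty,0]$.
\end{proof}

The rest of this section constructs our substitute for the interval. Let
\[
P(t)=t^4-t^3-t^2-t+1=t^2(z^2-z-3),\qquad z=t+t^{-1}.
\]
Its roots are $\delta^{\pm1}$ and $\zeta^{\pm1}$, where
\[
\delta+\delta^{-1}=\tfrac12(1+\sqrt{13}),\quad 0<\delta<1,\qquad \zeta+\zeta^{-1}=\tfrac12(1-\sqrt{13}),\quad |\zeta|=1 .
\]
The number $\zeta$ is not a root of unity, since $\zeta+\zeta^{-1}$ has a Galois conjugate greater than $2$. Put $c=\sqrt{2\delta}$ and define
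\[
L(x,y)=(y,\,cy-\delta x),\qquad \Theta(x,y)=(x+1/y,\,y),\qquad \Phi=L\circ\Theta .
\]
After a rescaling of coordinates, $\Phi$ is the member $(n,m,j)=(4,1,1)$ of the family in \cite{BK}, whose dynamics is studied there for parameters of modulus one. The surface below and the action on its cohomology are essentially those of \cite[\S2]{BK}. We give direct proofs for our real parameter.

\begin{lemma}\label{surface}
The birational map $\Phi$ is an automorphism of a simply connected complex surface $U\supset\CC^2$. It has two sinks. Moreover $H^i(U)=0$ for $i\ne0,2$, and the eigenvalues of $\Phi$ on $H^2(U)$ are $\delta^{\pm1},\zeta^{\pm1}$.
\end{lemma}

\begin{proof}
Let $\ell\subset\CC^2$ be a line through the origin and let $a\neq0$. Choose a basis $v,w$ with $v\in\ell$ and $\det(v,w)=1$, and write points as $\xi v+\eta w$. Blow up $\CC\PP^2$ three times along the branch of the hyperbola $\xi\eta=a$ through the point at infinity of $\ell$. With $s=1/\xi$, the three blow-ups have charts $(s,\eta)$, $(s,\xi\eta)$ and $(s,r)$, where
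\[
(\xi,\eta)=(1/s,\ as+rs^2).
\]
The centers do not depend on the basis, since another choice alters $\xi\eta$ by a multiple of $\eta^2$. Let $E(\ell,a)\cong\CC$ be the curve $s=0$ in the last chart. It is the third exceptional curve minus its intersection point with the second.

Say that a birational map \textit{carries} one curve to another if it is a local biholomorphism along the first and maps it bijectively onto the second. Let $\ell_0=\{y=0\}$.
\begin{enumerate}
\item[(a)] $L$ carries $E(\ell,a)$ to $E(L\ell,\delta a)$. Indeed $\det L=\delta$, and in the bases $(v,w)$ and $(Lv,\delta^{-1}Lw)$ the map reads $(s,r)\mapsto(s,\delta r)$.
\item[(b)] If $\ell\ne\ell_0$ and $a\ne1$, then $\Theta$ carries $E(\ell,a)$ to $E(\ell,a-1)$. Indeed, taking $w=(1,0)$ gives $y=-\xi$. So $\Theta$ reads $(\xi,\eta)\mapsto(\xi,\eta-1/\xi)$, which is the identity in the coordinates $(s,r)$.
\item[(c)] $\Theta$ carries $\ell_0$ to $E(\ell_0,1)$, and $E(\ell_0,-1)$ to $\ell_0$. Indeed, with $(\xi,\eta)=(x,y)$ we have
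\[
(x-a/y,\ y)=\big(r/(a+rs),\ s(a+rs)\big),
\]
so this map carries $E(\ell_0,a)$ to $\ell_0$. It equals $\Theta^{-1}$ for $a=1$ and $\Theta$ for $a=-1$.
\end{enumerate}

The eigenvalues of $L$ are $\sqrt\delta\,e^{\pm\pi i/4}$, so $L^4=-\delta^2\cdot\mathrm{id}$. The lines $\ell_j=L^j\ell_0$ for $j=1,2,3,4$ are spanned by $(0,1)$, $(1,c)$, $(2,c)$ and $(1,0)$. In particular they are distinct. Put $a_1=\delta$ and $a_{j+1}=\delta(a_j-1)$. Then $a_2,a_3<0$ and
\[
a_4=\delta^4-\delta^3-\delta^2-\delta=-1 .
\]
Let $Z$ be the surface obtained by performing the blow-ups for all four pairs $(\ell_j,a_j)$. Put $E_j=E(\ell_j,a_j)$, and consider the open subset
\[
U=\CC^2\cup E_1\cup E_2\cup E_3\cup E_4\subset Z.
\]
The map $\Phi$ is a biholomorphism from $\CC^2\setminus\ell_0$ to $\CC^2\setminus\ell_1$. By (a)--(c) it carries each curve in the sequence
\[
\ell_0,\ E_1,\ E_2,\ E_3,\ E_4,\ \ell_1
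\]
to the next. So $\Phi$ is an automorphism of $U$.

The $E_j$ are disjoint closed copies of $\CC$ in $U$, with complement $\CC^2$. Hence $U$ is simply connected. By the Thom isomorphism, its reduced cohomology is concentrated in degree two and has the basis $[E_1],\dots,[E_4]$. The function $x$ has divisor $\ell_1+E_1-E_2-E_3-E_4$ on $U$. Therefore $(\Phi^{-1})^*$ acts by
\[
[E_1]\mapsto[E_2]\mapsto[E_3]\mapsto[E_4]\mapsto-[E_1]+[E_2]+[E_3]+[E_4].
\]
Its characteristic polynomial is $P$, whose set of roots is closed under inversion.

Finally, note that $0<c<2\sqrt\delta<1+\delta$. The two points $(y,y)$ with $\delta/y^2=c-1-\delta$ are fixed by $\Phi$. At each of them the differential has determinant $\delta\in(0,1)$ and real trace $2c-1-\delta$. Since $|2c-1-\delta|<1+\delta$, both eigenvalues lie in the open unit disc.
\end{proof}

\begin{lemma}\label{dissipative}
The automorphism $\Phi$ of $U$ is dissipative.
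\end{lemma}

\begin{proof}
The connected curve $D=Z\setminus U$ consists of the line at infinity $C_\infty$, of self-intersection $-3$, and four chains $F_j\cup F_j'$ of two $(-2)$--curves, with $F_j$ meeting $C_\infty$. The self-intersection of $mC_\infty+\sum(p_jF_j+q_jF_j')$ is
\[
-\tfrac13m^2-\sum_{j=1}^4\Big(\tfrac32\big(p_j-\tfrac23m\big)^2+2\big(q_j-\tfrac12p_j\big)^2\Big).
\]
So the intersection form of $D$ is negative definite. By Grauert's criterion \cite{Grauert}, $D$ contracts to a point $o$ of a compact normal surface $\widehat U=U\cup\{o\}$. The automorphism $\Phi$ extends to a homeomorphism of this one-point compactification, and the extension is biholomorphic by normality. We show that $o$ is repelling.

Let $\mm$ be the maximal ideal of the local ring at $o$. For a germ $g$ at $o$, let $\nu(g)$ be the order of vanishing of its pullback along $C_\infty$. Put $I_j=\{g:\nu(g)\ge j\}$, so that $I_1=\mm$. Izumi's theorem \cite{Izumi,BFJ} states that for a divisorial valuation $\nu$ centered at a normal point, there is a constant $\kappa$ with $\nu(g)\le\kappa\max\{k:g\in\mm^k\}$ for all $g\neq0$. Hence $I_j\subset\mm^2$ for $j>\kappa$, and the $I_j$ induce a finite filtration of $\mm/\mm^2$ ending in zero.

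Let $p\in\CC^2$ lie on none of the four lines $\ell_1,\dots,\ell_4$, and let $g\in I_j$. As $\lambda\to\infty$ we have, locally uniformly in $p$,
\[
\Phi^4(\lambda p)=-\delta^2\lambda p+O(\lambda^{-1}),\qquad g(\lambda p)=\lambda^{-j}g_j(p)+O(\lambda^{-j-1}),
\]
where $g_j$ is holomorphic and homogeneous of degree $-j$. It follows that
\[
g\circ\Phi^4\equiv(-\delta^2)^{-j}g\pmod{I_{j+1}} .
\]
So every eigenvalue of $\Phi^*$ on $\mm/\mm^2$ has modulus greater than one.

Embed the germ $(\widehat U,o)$ in its Zariski tangent space, and extend $\Phi^{-1}$ to a holomorphic germ on that space. The differential of the extension has spectral radius less than one, so the extension is a contraction near $o$ for a suitable norm. Thus $o$ has an open neighborhood $O$ in $\widehat U$ such that $\Phi^{-j}(O)$ shrinks to $o$ as $j\to\infty$. A compact subset of $U$ misses $\Phi^{-j}(O)$ for large $j$, so we may take $Q=\widehat U\setminus O$.
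\end{proof}

\section{Proof of main theorems}\label{sec3}

Call a map between connected spaces \textit{good} if it induces isomorphisms on fundamental groups and on rational cohomology. We use the following form of the nerve theorem (see \cite[\S4]{Segal} and \cite[\S4]{DI}).

\begin{theorem}[Segal, Dugger--Isaksen]\label{nerve}
Let $\{T_\sigma\}$ be a finite open cover of a manifold $T$ that is closed under nonempty intersections, and order it by inclusion. Then the natural map $\hocolim_\sigma T_\sigma\to T$ is a homotopy equivalence.
\end{theorem}

\begin{proposition}\label{realize}
Let $K$ be a finite connected complex of dimension $\le d$. There are a complex manifold $V$ of complex dimension $6(d+1)$, a dissipative automorphism $\varphi$ of $V$, and a good map $T(\varphi)\to K\times S^1$.
\end{proposition}

\begin{proof}
\textit{Step 1: cubes.} Let $B_0,B_1\subset U$ be the basins of the two sinks of $\Phi$. They are disjoint. A face $\sigma$ of a cube $[0,1]^k$ is a product of factors $\{0\}$, $\{1\}$ and $[0,1]$. Replacing these by $B_0$, $B_1$ and $U$ respectively, we obtain a simply connected open set $U_\sigma\subset U^k$. With the convention $U_\emptyset=\emptyset$, we have $U_\sigma\cap U_{\sigma'}=U_{\sigma\cap\sigma'}$. The automorphism
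\[
\Psi=\Phi\times\Phi^2\times\Phi^4\times\dots\times\Phi^{2^{k-1}}
\]
preserves each $U_\sigma$, and it is dissipative there by Lemma \ref{dissipative}.

By Lemma \ref{surface} and the K\"unneth formula, every eigenvalue of $\Psi$ on $H^{>0}(U_\sigma)$ has the form
\[
\delta^p\zeta^q,\qquad p=\sum_{i\in I}\pm2^i,\quad q=\sum_{i\in J}\pm2^i,
\]
where $I$ and $J$ are disjoint and not both empty. A nonempty signed sum of distinct powers of two is nonzero. So if $I\ne\emptyset$, the eigenvalue does not have modulus one. If $I=\emptyset$, it is $\zeta^q$ with $q\ne0$. In neither case is it equal to $1$. By the Wang sequence,
\begin{equation}\label{local}
\text{the projection }T(\Psi|_{U_\sigma})\to S^1\text{ is good for every face }\sigma .
\end{equation}

\textit{Step 2: products of trees.} We pass to a covering space, so that the dimension will depend only on $d$. Let $\Gamma$ be the $1$--skeleton of $[0,1]^3$, and let $G\subset U^3$ be the union of the $U_\sigma$ over the cells $\sigma$ of $\Gamma$. The universal cover $\mathcal T$ of $\Gamma$ is the trivalent tree. Write $\bar\sigma$ for the image in $\Gamma$ of a cell $\sigma$ of $\mathcal T$.

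Take a copy $V_e$ of $U_{\bar e}$ for each edge $e$ of $\mathcal T$. At each vertex $v$, glue the three adjacent copies along their common open subset $U_{\bar v}$, and call its image $V_v$. The two subsets $V_v\subset V_e$ belonging to the ends of $e$ are disjoint, so no further identifications arise. The resulting space $\widetilde G$ is a covering space of $G$, because the preimage of $U_{\bar e}$ is the disjoint union of the $V_e$ with $e$ lying over $\bar e$. In particular $\widetilde G$ is a complex manifold of dimension six.

Now take $k=3(d+1)$, so that $\Gamma^{d+1}\subset[0,1]^k$. Forming products gives an open set $V_\sigma\subset\widetilde G^{\,d+1}$ for each cell $\sigma$ of $\mathcal T^{d+1}$, with
\[
V_\sigma\cong U_{\bar\sigma},\qquad V_\sigma\cap V_{\sigma'}=V_{\sigma\cap\sigma'} .
\]
The copies of $\Psi$ on the $V_\sigma$ agree on overlaps. They define an automorphism $\widetilde\Psi$ of $\widetilde G^{\,d+1}$ that preserves every $V_\sigma$.

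\textit{Step 3: a model of $K$.} We claim that $K$ is homotopy equivalent to a finite subcomplex $K'$ of $\mathcal T^{d+1}$. We may assume $K$ is simplicial. After barycentric subdivision, its vertices can be colored by $0,\dots,d$ so that the vertices of each simplex have distinct colors. Let $\mathcal V$ be the set of vertices.

For each color $i$, choose a long finite path $\gamma_i$ in $\mathcal T$. For the vertices $u\in\mathcal V$ of color $i$, choose distinct edges $e_u$ having exactly one endpoint on $\gamma_i$. Let $\mathcal T_i$ be the union of $\gamma_i$ and these edges. Let $x_u:\mathcal T_i\to[0,1]$ be the function that vanishes off $e_u$ and increases linearly along $e_u$ from $0$ on $\gamma_i$ to $1$ at the other end. Together these functions give a piecewise linear map
\[
\rho:\mathcal T_0\times\dots\times\mathcal T_d\longrightarrow[0,1]^{\mathcal V},
\]
which sends open cells onto open faces. Its image consists of the points with at most one nonzero coordinate of each color. Its nonempty fibers are products of points and paths.

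Let $K_\square\subset[0,1]^{\mathcal V}$ be the set of points whose support is a simplex of $K$ and whose largest coordinate is $1$. This is a union of faces contained in the image of $\rho$, and radial projection identifies it with $K$. Hence $K'=\rho^{-1}(K_\square)$ is a finite subcomplex. The map $K'\to K_\square$ is a piecewise linear surjection of compact polyhedra with contractible fibers, so it is a homotopy equivalence \cite{Smale}.

\textit{Step 4: assembly.} Put
\[
V=\bigcup_{\sigma\subset K'}V_\sigma,\qquad \varphi=\widetilde\Psi|_V .
\]
This is a finite union of invariant open sets on which $\varphi$ is dissipative, so $\varphi$ is dissipative. The open sets $T_\sigma=T(\varphi|_{V_\sigma})$ cover $T(\varphi)$ as in Theorem \ref{nerve}, and they are ordered like the cells of $K'$. Their projections to $S^1$ form a map to a constant diagram, and hence give a map
\[
T(\varphi)\simeq\hocolim_\sigma T_\sigma\longrightarrow\hocolim_\sigma S^1=K'\times S^1\simeq K\times S^1 .
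\]
By \eqref{local}, each map $T_\sigma\to S^1$ is a rational homology isomorphism. Each is also $2$--connected, since $\pi_2(S^1)=0$. Homotopy colimits preserve both properties, so the displayed map is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(V,\varphi)$ be given by Proposition \ref{realize}, and put $m=n-6(d+1)\ge2$. The automorphism
\[
\psi(v,z)=(\varphi(v),z/2)\quad\text{of}\quad W=V\times\CC^m
\]
is dissipative. Let $\Lambda$, $X$ and $Y$ be given by Lemma \ref{orbit} for $\psi$. Being compact and invariant, $\Lambda$ lies in $V\times\{0\}$.

The mapping torus $T(\psi)$ is a vector bundle of real rank $2m\ge4$ over $T(\varphi)$. So there is a good map
\[
Y\simeq T(\psi)\simeq T(\varphi)\longrightarrow K\times S^1 .
\]
The set $T(\psi|_\Lambda)$ is a closed subset of the zero section. By general position, its complement in $T(\psi)$ is connected and has the same fundamental group. By Lemma \ref{orbit}, $X$ is therefore connected and $\pi_1(X)\to\pi_1(Y)$ is an isomorphism.

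The rational homology of $Y$ vanishes above degree $d+1$. Lefschetz duality gives
\[
H^i(Y,X)\cong H_{2n+1-i}(Y;\QQ)=0\qquad\text{for }i\le 2n-d-1 .
\]
So $H^i(Y)\to H^i(X)$ is an isomorphism for $i\le2n-d-2$, and in particular for $i\le n$. The composite $X\to Y\to K\times S^1$ is the required map.
\end{proof}

\begin{remark}
The Euler characteristic of $X$ vanishes, because $\chi(\partial Y)=2\chi(Y)$ and $Y$ has the rational homology of $K\times S^1$. Rings with nonzero Euler characteristic, where the arithmetic of \cite{AM,Hu,Su} comes into play, are beyond the reach of this construction.
\end{remark}

\begin{proof}[Proof of Theorem \ref{hopf}]
Write $d+1+N=2n$. The bound on $N$ says that $n\ge6d+8$. Let $f:X\to M\times S^1$ be given by Theorem \ref{main}, and use $f^*$ to identify $R=H^*(M\times S^1)$ with $H^{\le n}(X)$. Then $R$ is a Poincar\'e duality algebra of formal dimension $d+1$.

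By Poincar\'e duality on $X$, there is a class $u\in H^N(X)$ that pairs nontrivially with the line $R^{d+1}$. The pairing $(a,b)\mapsto\int_Xabu$ on $R$ is then nondegenerate. So multiplication by $u$ is an injection $R\to H^{>n}(X)$. The two spaces have the same dimension by \eqref{double}, and hence
\[
H^*(X)=R\oplus Ru .
\]
By a theorem of Serre \cite{Serre}, on a finite complex of dimension at most $2N-2$ every rational class of degree $N$ is, up to a nonzero rational factor, pulled back from the generator of $H^N(S^N)$. This applies to $u$, since $2n=N+d+1\le2N-2$. Let $h:X\to S^N$ be the resulting map. By the K\"unneth formula,
\[
(f,h):X\to M\times S^1\times S^N
\]
induces an isomorphism on rational cohomology. It induces one on fundamental groups because $f$ does and $N\ge2$.
\end{proof}

\end{document}
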